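\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\V}{\mathcal V}
\newcommand{\I}{\mathcal I}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Dc}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\Nb}{\mathbf N}
\newcommand{\Hb}{\mathbf H}
\newcommand{\Ib}{\mathbf I}
\newcommand{\eps}{\varepsilon}
\newcommand{\cor}[3]{\langle #1\,|\,#2\,|\,#3\rangle}

\title[Higher-spin symmetry in affine Toda field theories]{Higher-spin symmetry in affine Toda field theories: conservation laws and commuting charges}
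\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the affine Toda field theories with real coupling, including the sinh-Gordon model, have infinitely many commuting local conserved charges. The result concerns the non-perturbative, probabilistic construction on the cylinder and holds in the whole subcritical range of the coupling.

For an arbitrary sum of subcritical exponential interactions, we construct all chiral descendant fields and show that the Ward identity given by first-order perturbation theory is exact. The algebraic integrals of motion of Feigin and Frenkel then become algebraically independent self-adjoint operators, which commute with the Hamiltonian and with each other.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Higher-spin symmetry without conformal invariance}

\subsubsection{Integrable quantum field theory}
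A two-dimensional quantum field theory is called integrable when it has infinitely many commuting conserved charges, each of them the integral of a local current. In physics such charges are the starting point of exact solutions, because they force scattering to factorise \cite{ZZ}.

The usual way to find them is due to Zamolodchikov \cite{Za}. One views the model as a perturbed conformal field theory and computes, at first order in the perturbation, the $\bar\partial$-derivative of a field that was holomorphic. A count of dimensions suggests that higher orders do not contribute. If the first-order term is a $\partial$-derivative, one has a conservation law.

\subsubsection{Affine Toda field theories}
We consider fields $\Phi$ with values in $\R^r$, on the cylinder with coordinate $z=t+\ii\theta$, $\theta\in\T=\R/2\pi\Z$. The action is
\begin{equation}\label{eq:action}
\int\Big(\frac1{4\pi}|\nabla\Phi|^2+\sum_{i=1}^n\mu_ie^{\alpha_i\cdot\Phi}\Big)d^2z,\qquad \mu_i>0,\quad \alpha_i\in\R^r,\quad 0<|\alpha_i|<2 .
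\end{equation}
The bound $|\alpha_i|<2$ is the subcritical range of Gaussian multiplicative chaos. In an \emph{affine Toda theory}, $\alpha_i=\gamma e_i$, where $\gamma>0$ and $e_1,\dots,e_{r+1}$ are the projections to $\R^r$ of the simple roots of an affine Lie algebra. The sinh-Gordon model has $r=1$ and exponents $\pm\gamma$. The Bullough--Dodd model has exponents $\gamma$ and $-\gamma/2$.

The first-order computation is algebraic. Let $\V$ be the polynomial algebra in symbols $\Phi_a^{(k)}$, for $k\ge1$ and $1\le a\le r$. The symbol $\Phi^{(k)}_a$ stands for $\partial^k\Phi_a$ and has \emph{weight} $k$. For $\beta\in\R^r$ put $\V_\beta=\V e^{\beta\cdot\Phi}$, where the exponential has weight $0$, and let $\partial$ be the obvious derivation. With the contraction $\partial\Phi_a(z)\Phi_b(w)\sim-\delta_{ab}/(2(z-w))$, the space $\V$ is a Heisenberg vertex algebra and $\V_\beta$ is a module over it \cite{FBZ}. We write $P_{(k)}O$ for the coefficient of $(z-w)^{-k-1}$ in the Wick expansion of $P(z)O(w)$. The screening operator $Q_i:\V\to\V_{\alpha_i}$ is
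\begin{equation}\label{eq:screening}
Q_iP=e^{\alpha_i\cdot\Phi}\operatorname*{Res}_{y=0}\ \exp\Big(\sum_{k\ge1}\frac{y^k}{k!}\alpha_i\cdot\Phi^{(k)}\Big)\,P\Big(\Phi^{(k)}+\frac{(k-1)!}{2y^k}\alpha_i\Big).
\end{equation}

We call $P\in\V$, without constant term, a \emph{density} if $Q_iP=\partial R_i$ for some $R_i\in\V_{\alpha_i}$ and every $i$. The $R_i$ are unique, since $\partial$ is injective on $\V_{\alpha_i}$. Densities modulo $\partial\V$ form a Lie algebra $\I$ with bracket $P_{(0)}P'$. For instance $\partial\Phi\cdot\partial\Phi$ is always a density, and for the sinh-Gordon model so is
\[
(\partial\Phi)^4+\Big(3+\frac{\gamma^2}4+\frac4{\gamma^2}\Big)(\partial^2\Phi)^2 .
\]
Examples of low weight go back to \cite{SY}. Feigin and Frenkel \cite{FF} showed that for affine Toda theories at generic coupling $\I$ is abelian and infinite-dimensional.

This does not yet give operators in the interacting theory. No convergent expansion in the $\mu_i$ is available: only the potential confines the zero mode, and the integral of $e^{\alpha_i\cdot\Phi}$ has finitely many integer moments.

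\subsubsection{The probabilistic approach}
Guillarmou, Gunaratnam and Vargas \cite{GGV} constructed the sinh-Gordon model on the cylinder and proved that its Hamiltonian has discrete spectrum. Integrability appears there as an expectation from physics. For the model in infinite volume see \cite{ABBD}, and for an integrable lattice version see \cite{BT}. For the related sine-Gordon model, higher currents are renormalised perturbatively in \cite{Zan}, and composite observables are studied by stochastic analysis in \cite{GP}.

In the conformal case, non-perturbative Ward identities were proved for Liouville theory in \cite{KRV}. For the spin-three current of $\mathfrak{sl}_3$ Toda theory they were proved by Cercl\'e and Huang \cite{CHuang} and, with a boundary, by Cercl\'e and Huguenin \cite{CH}. General $W$-algebras are realised through the Gaussian free field in \cite{Cer}.

Our first result applies to every action \eqref{eq:action}. Set
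\[
\kappa_i=2+|\alpha_i|^2/2,
\]
and call $\beta$ \emph{admissible} if $\alpha_i\cdot\beta<\kappa_i$ for all $i$. The vectors $0,\alpha_1,\dots,\alpha_n$ are admissible, because $\alpha_i\cdot\alpha_j\le(|\alpha_i|^2+|\alpha_j|^2)/2$. Correlations are taken on a slab $[a,b]\times\T$, between two states $F,G$ in a dense subspace $\Sc$ of the Hilbert space $\Hc$. These objects are defined in Section~\ref{sec:frame}.

\begin{theorem}\label{thm:local}
Let $O_j\in\V_{\beta_j}$, with $\beta_j$ admissible, and let $P\in\V$.
\begin{enumerate}
\item The correlation $\cor F{\prod_jO_j(x_j)}G$, regularised by removing the interaction from the discs $B(x_j,\eps)$, has a limit as $\eps\to0$. No counterterm beyond Wick ordering is needed. The limit is smooth in the distinct interior points $x_j$.
\item Inside correlations, and away from the other insertions,
\begin{equation}\label{eq:ward}
\partial_x\,O_j(x)=(\partial O_j)(x),\qquad \bar\partial_x\,P(x)=\pi\sum_i\mu_i\,(Q_iP)(x).
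\end{equation}
\item If $Q_iP=0$ for all $i$, then $P(z)$ is holomorphic, and its Laurent expansion at $x_j$ is
$P(z)O_j(x_j)=\sum_k(z-x_j)^{-k-1}(P_{(k)}O_j)(x_j)$.
\end{enumerate}
\end{theorem}

When the $\alpha_i$ are a common multiple of the simple roots of a simple Lie algebra, part (3) gives the local Ward identities of conformal Toda theory for the whole $W$-algebra, in every type.

For a density $P$, the identities \eqref{eq:ward} say that the following one-form is closed:
\begin{equation}\label{eq:current}
j_P=P(z)\,dz+\pi\sum_i\mu_iR_i(z)\,d\bar z .
\end{equation}
Call the potential \emph{confining} if $0$ is interior to the convex hull of the $\alpha_i$. The Hamiltonian $\Hb$ then has discrete spectrum, and we let $\Dc$ be the linear span of its eigenvectors.

\begin{theorem}\label{thm:charges}
Assume that the potential is confining. For each density $P$, the integral $\frac1{2\pi\ii}\oint j_P$ around the cylinder defines an operator $\Ib_P$ on $\Dc$, which depends only on the class of $P$ in $\I$. Moreover:
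\begin{enumerate}
\item $\Ib_P$ commutes with $\Hb$ and with the rotations of $\T$;
\item if $P$ is real of weight $s$, then $\ii^s\Ib_P$ is essentially self-adjoint;
\item $[\Ib_P,\Ib_{P'}]=\Ib_{P_{(0)}P'}$;
\item if $P_1,\dots,P_k$ commute and are linearly independent in $\I$, then $\Ib_{P_1},\dots,\Ib_{P_k}$ are algebraically independent.
\end{enumerate}
\end{theorem}

An affine Lie algebra has an infinite periodic sequence of positive exponents. For the sinh-Gordon model it is $1,3,5,\dots$. Together with \cite{FF}, Theorem~\ref{thm:charges} gives our main result.

\begin{theorem}\label{thm:toda}
Consider an affine Toda theory with $0<\gamma<2/\max_i|e_i|$ and arbitrary $\mu_i>0$. For each positive exponent $s$, counted with multiplicity, there is a self-adjoint charge given by a local current \eqref{eq:current} whose density has weight $s+1$. These charges are algebraically independent. The space $\Hc$ has an orthonormal basis of joint eigenvectors of $\Hb$, of the rotations and of all the charges.
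\end{theorem}

\subsection{The method and its scope}

\subsubsection{Remainders and spin}
We take our starting point from \cite{CH}. There a higher-spin current is written as a Wick polynomial, and the interaction is removed near the insertion. Gaussian integration by parts then produces total derivatives, so that everything reduces to remainders on the boundary of the removed region. In \cite{CH} these are handled by explicit symmetrisation identities for $\mathfrak{sl}_3$ and by fusion estimates.

For a field of weight $s$ the remainders carry a factor $\eps^{-s}$, and for large $s$ bounds on their absolute values cannot absorb it. We use instead that a chiral field of weight $s$ also has angular momentum $s$. The free Hamiltonian in radial quantisation dominates the angular momentum; this is the familiar spectrum condition. Adding a nonnegative rotation-invariant potential preserves the inequality, and this cancels $\eps^{-s}$ exactly. Any small power of $\eps$ is then enough to conclude, and moments of the chaos of small order provide one. The idea of obtaining descendants as long-time limits of a Feynman--Kac evolution comes from \cite{GKRV}, where it is used for Liouville theory.

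\subsubsection{What is not proved}
Complex conjugation gives a second commuting family, built from $\bar\partial\Phi$. We do not prove that the two families commute with each other. That question involves fields whose weight exceeds their angular momentum, and our estimate does not cover them. We also do not compute the joint spectrum.

\section{The framework and the main estimates}\label{sec:frame}

\subsection{The probabilistic setting}

\subsubsection{Free field and multiplicative chaos}
We use the conventions of \cite{GGV,GKRV}, with $r$ components. Let $\Omega$ be the space of $\R^r$-valued distributions
\[
\varphi(\theta)=\sum_{k\ne0}\varphi_ke^{\ii k\theta},\qquad \varphi_k=\overline{\varphi_{-k}}=\frac{u_k+\ii v_k}{2\sqrt k}\quad(k>0).
\]
Under the measure $\mathbb P$, the $u_k,v_k$ are independent standard Gaussian vectors. Let $(\varphi_t)_{t\geq0}$ be the stationary Ornstein--Uhlenbeck process in which the $k$th mode relaxes at rate $k$. We write $e^{-t\Nb}$ for its semigroup and $\E_\varphi$ for conditioning on its initial value. Let $B$ be an independent standard Brownian motion in $\R^r$.

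Nelson's theorem \cite{Ne} says that $e^{-t\Nb}$ is a contraction from $L^p(\Omega)$ to $L^q(\Omega)$ when $p>1$ and $q-1\le e^{2t}(p-1)$.

On the slab $\Sigma=[a,b]\times\T$ the free field is
\[
\Phi(t+\ii\theta)=c+B_{t-a}+\varphi_{t-a}(\theta),\qquad c\in\R^r .
\]
Locally, the covariance of each component is $-\log|z-z'|$ plus a smooth function. If $\Phi^\eps$ denotes the circle average, the chaos measures are
\[
M_i=\lim_{\eps\to0}\eps^{|\alpha_i|^2/2}e^{\alpha_i\cdot\Phi^\eps}d^2z=e^{\alpha_i\cdot(c+B_{t-a})}N_i,\qquad M=\sum_i\mu_iM_i .
\]
Here $N_i$ is the chaos of $\alpha_i\cdot\varphi_t(\theta)$, normalised to have mean $dt\,d\theta$. It is also the limit of its truncations in Fourier modes \cite{Sh}. The mass of a disc or of a slab has finite moments of all orders in $(-\infty,4/|\alpha_i|^2)$ \cite{RV}.

Put
\[
\Hc=L^2(\R^r\times\Omega,dc\otimes\mathbb P),\qquad \Sc=\bigcap_{L>0}e^{-L|c|}\Hc .
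\]
Writing $\Phi_t$ for the slice at time $t$, we attach to a random variable $W$ the operator $\K(W)$ defined by
\[
\langle F,\K(W)G\rangle=\int_{\R^r}\E\big[\overline{F(\Phi_b)}\,W\,G(\Phi_a)\big]dc .
\]
By the Markov property, stacking slabs composes these operators, with later times on the left. The operators $\K(e^{-M(\Sigma)})$ thus form a semigroup of contractions. It is self-adjoint by time reversal, and strongly continuous because $M(\Sigma)\to0$ as $b\to a$. We write it as $e^{-(b-a)\Hb}$.

\subsubsection{The field in a disc}
Let $B(x,\rho)$ be a disc embedded in the interior of $\Sigma$. Write the trace of $\Phi$ on its boundary as $c_{x,\rho}+\varphi_{x,\rho}$, with $\varphi_{x,\rho}\in\Omega$. We use the domain Markov property and conformal covariance in the following standard form. Given the field outside the disc, $\Phi(x+\rho e^{-t+\ii\theta})$ has the law of $c_{x,\rho}+B_t+\varphi_t(\theta)$ started at $\varphi_{x,\rho}$. In these coordinates
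\begin{equation}\label{eq:radial}
\mu_iM_i=m_i\,e^{\alpha_i\cdot B_t-\kappa_it}N_i,\qquad m_i=m_i(x,\rho):=\mu_i\rho^{\kappa_i}e^{\alpha_i\cdot c_{x,\rho}} .
\end{equation}

The \emph{reference disc} is the unit disc $\D$ with the field $\Phi(e^{-t+\ii\theta})=B_t+\varphi_t(\theta)$ and with couplings $m\in(0,\infty)^n$ in place of $\mu$. Its covariance is exactly $-\log|y-y'|$. There we write $M^m(\psi)=\sum_im_i\int_\D\psi\,dM_i$ and $|m|=\sum_im_i$.

A function on $\Omega$ has \emph{spin} $s$ if $f(\varphi(\cdot+\vartheta))=e^{\ii s\vartheta}f(\varphi)$ for all $\vartheta$. The space $L^2(\Omega)$ is the orthogonal sum of the spaces of Wick polynomials of weight $l$ in the $\varphi_k$ and weight $\bar l$ in the $\overline{\varphi_k}$, where $k>0$. On such a space $\Nb=l+\bar l$ and the spin is $l-\bar l$. Hence
\begin{equation}\label{eq:spectrum}
\Nb\ge|s|\quad\text{on functions of spin }s .
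\end{equation}
For $s\ge0$, equality holds exactly on the polynomials of weight $s$ in the $\varphi_k$, $k>0$.

\subsubsection{Wick calculus}
Let $O=Pe^{\beta\cdot\Phi}$ have weight $s$. Let $\widehat O(\varphi)$ be the polynomial $P$ evaluated at $\Phi^{(k)}=k!\,\varphi_k$, and set
\[
O_\rho(x)=\rho^{|\beta|^2/2-s}e^{\beta\cdot c_{x,\rho}}\,\widehat O(\varphi_{x,\rho}).
\]
Up to the factor $\rho^{|\beta|^2/2}$, this is $O$ evaluated at $x$ on the harmonic extension of the trace.

Let $D$ be a larger disc. Given the outside of $D$, the field has a harmonic mean $h$ and covariance $-\log|y-y'|+k(y,y')$, with $k$ harmonic in each variable. Consider the generating function
\[
O=\exp\Big(\beta\cdot\Phi+\sum_lt_l\cdot\Phi^{(l)}\Big),\qquad\text{and put}\quad \ell_x(h)=\beta\cdot h(x)+\sum_lt_l\cdot\partial^lh(x).
\]
For the kernel $-\log|y-y'|$ on a circle of radius $\rho$, the average has variance $-\log\rho$. The positive Fourier modes have zero contractions with each other and with the average. Therefore
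\begin{equation}\label{eq:wick}
O^D(x):=\E[O_\rho(x)\mid\text{outside of }D]=\exp\Big(\ell_x(h)+\tfrac12(\ell_x\otimes\ell_x)(k)\Big).
\end{equation}
This is independent of $\rho$ and smooth in $x$. We have $\partial_x\ell_x=\ell_x\circ\partial$, and if $\beta=0$ then $\bar\partial_x\ell_x$ vanishes on harmonic functions. Thus
\begin{equation}\label{eq:freeder}
\partial_xO^D=(\partial O)^D,\qquad\bar\partial_xP^D=0\quad(P\in\V).
\end{equation}

For insertions on disjoint circles, one multiplies the expressions \eqref{eq:wick} by the exponential of the cross contractions. Expanding $\ell_y$ in a Taylor series at $0$ gives Wick's theorem in the reference disc: for $P\in\V$, $l\in\Z$ and small $\rho$,
\begin{equation}\label{eq:freeope}
\frac1{2\pi\ii}\oint_{|y|=1/2}y^l\,\E_\varphi[P_\rho(y)O_\rho(0)]\,dy=\widehat{P_{(l)}O}(\varphi).
\end{equation}

\subsection{Moment bounds}

\begin{lemma}\label{lem:transfer}
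Let $x$ range over a compact subset of the interior of the slab, or of the reference disc (where $c=0$). There is $\rho_0>0$ with the following property. If $\rho\le\rho_0$, $p\ge1$, $L\geq0$, and $\|f(c',\cdot)\|_{2p}\le e^{L|c'|}$ for all $c'$, then
\[
\|f(c_{x,\rho},\varphi_{x,\rho})\|_p\le Ce^{L|c|},
\]
with $C$ independent of $x$, $c$ and $f$.
\end{lemma}

\begin{proof}
Mehler's formula and the Cauchy--Schwarz inequality give
\[
|e^{-T\Nb}g(\varphi)|\le C_T\,\Xi_T(\varphi)\|g\|_2,\qquad \Xi_T=\exp\sum_{k>0}e^{-kT}(|u_k|^2+|v_k|^2).
\]
Fix $R$ so small that the discs $B(x,R)$ are embedded and stay in a compact subset of the interior. The coordinates $u_k,v_k$ of $\varphi_{x,R}$ are centred Gaussian vectors with uniformly bounded variances. By Jensen's inequality with weights $2^{-k}$, the variable $\Xi_T(\varphi_{x,R})$ is bounded in $L^2$ for $T$ larger than some $T_0$.

Take $\rho_0=Re^{-T_0}$ and $T=\log(R/\rho)$. Given the outside of $B(x,R)$, the conditional expectation of $|f(c_{x,\rho},\varphi_{x,\rho})|^p$ is at most $C\,\Xi_T(\varphi_{x,R})e^{pL|c_{x,R}|}$. Since $c_{x,R}-c$ is a centred Gaussian vector, Cauchy--Schwarz concludes.
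\end{proof}

\begin{lemma}\label{lem:slab}
There is $p<\infty$, depending only on $b-a$, such that the following holds. If $\|W\|_p\le Ae^{K|c|}$ for all $c$, with $K\in\R$, then for every $L\in\R$
\[
|\langle F,\K(W)G\rangle|\le C_LA\,\|e^{-L|c|}F\|_\Hc\,\|e^{(K+L)|c|}G\|_\Hc .
\]
In particular $\K(W)$ maps $\Sc$ to $\Sc$.
\end{lemma}

\begin{proof}
Let $\tau=b-a$ and $q=2/(1+e^{-\tau})\in(1,2)$, and let $p$ be conjugate to $q$. Nelson's theorem, applied conditionally on $B$, gives
\[
\E|F(\Phi_b)G(\Phi_a)|^q\le\|G(c,\cdot)\|_2^q\ \E\|F(c+B_\tau,\cdot)\|_2^q .
\]
By H\"older's inequality the integrand at $c$ is therefore at most
\[
Ae^{K|c|}\|G(c,\cdot)\|_2\big(\E\|F(c+B_\tau,\cdot)\|_2^2\big)^{1/2}.
\]
Apply Cauchy--Schwarz in $c$, and use $e^{-L|c|}\le e^{-L|c+B_\tau|}e^{|L||B_\tau|}$.
\end{proof}

For the sinh-Gordon model the next statement is proved in \cite{GGV}.

\begin{lemma}\label{lem:compact}
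If the potential is confining, then $e^{-\tau\Hb}$ is compact and maps $\Hc$ into $\Sc$ for every $\tau>0$. Hence $\Dc$ is dense, $\Dc\subset\Sc$, and the eigenspaces of $\Hb$ are finite-dimensional.
\end{lemma}

\begin{proof}
We have $\max_i\alpha_i\cdot c\ge\delta|c|$ for some $\delta>0$. The negative moments of the chaos give $\|e^{-M(\Sigma)}\|_p\le C_Le^{-L|c|}$ for every $L$. By Lemma~\ref{lem:slab}, $e^{L|c|}e^{-\tau\Hb}$ is bounded.

Thus $e^{-\tau\Hb}$ is the norm limit of $\mathbf 1_{|c|\le R}\,e^{-\tau\Hb}$ as $R\to\infty$. The latter operator has a nonnegative kernel, dominated by the corresponding free kernel. That kernel is square integrable, because $e^{-\tau\Nb}$ is Hilbert--Schmidt.
\end{proof}

\subsection{The radial flow}

\subsubsection{The spin estimate}
Fix an admissible $\beta$ and an integer $s$. A function $f(m,\varphi)$ defines an insertion of \emph{type} $(\beta,s)$ by
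\[
f_\rho(x)=\rho^{|\beta|^2/2-s}e^{\beta\cdot c_{x,\rho}}f\big(m(x,\rho),\varphi_{x,\rho}\big).
\]
For $\eps=\rho e^{-t}$, equation \eqref{eq:radial} and Girsanov's theorem for $B$ give
\begin{equation}\label{eq:flow}
\E\big[f_\eps(x)\,e^{-M(B(x,\rho)\setminus B(x,\eps))}\ \big|\ \text{outside of }B(x,\rho)\big]=(U_tf)_\rho(x).
\end{equation}
Here $U_t$ is the semigroup
\begin{gather*}
U_tf(m,\varphi)=e^{st}\,\E_\varphi\big[f(m_t,\varphi_t)e^{-A_t}\big],\\
m_{i,t}=m_i\,e^{\alpha_i\cdot B_t-(\kappa_i-\alpha_i\cdot\beta)t},\qquad A_t=\sum_i\int_{[0,t]\times\T}m_{i,u}\,N_i(du\,d\theta).
\end{gather*}
Its free counterpart is $U^0_t=e^{t(s-\Nb)}$. Both preserve spin. We abbreviate $f(m,\cdot)$ to $f(m)$.

\begin{lemma}\label{lem:spin}
Assume that $s\le0$, or that $f(m)$ has spin $s$ for all $m$. Then
\[
\|U_tf(m)\|_2\le\E\|f(m_t)\|_2 .
\]
\end{lemma}

\begin{proof}
The case $s\le0$ is clear, so let $s>0$. Condition on $B$. By Minkowski's inequality it suffices to show that $g\mapsto\E_\varphi[g(\varphi_t)e^{-A_t}\mid B]$ has norm at most $e^{-st}$ on the functions of spin $s$ in $L^2(\Omega)$.

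Replace each $N_i$ by its Fourier truncation, and the time integral by a Riemann sum with step $t/J$. The operator becomes a product of $J$ factors $e^{-t\Nb/J}$, alternating with multiplications by rotation-invariant functions with values in $[0,1]$. Every factor preserves spin, so by \eqref{eq:spectrum} the norm is at most $e^{-st}$.

Let $J\to\infty$, and then remove the truncation. The weights lie in $[0,1]$ and converge in probability. The operators therefore converge strongly, and the bound persists.
\end{proof}

\subsubsection{Fixed points of the flow}

\begin{defi}\label{def:seed}
A \emph{seed} of type $(\beta,s)$ is a function $f(m,\varphi)$ such that:
\begin{enumerate}
\item if $s>0$, then $f(m)$ has spin $s$ for all $m$;
\item there are $p>1$, $K\ge\eta>0$ and $g\in L^p(\Omega)$ with $\|f(m)-g\|_p\le C(|m|^\eta+|m|^K)$.
\end{enumerate}
We call $g$ its \emph{free part}. Its \emph{symbol} is the element $O\in\V_\beta$ of weight $s$ such that $U_t^0g\to\widehat O$ in $L^2$ as $t\to\infty$.
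\end{defi}

The symbol exists by Nelson's theorem and \eqref{eq:spectrum}. It equals $(\E g)\,e^{\beta\cdot\Phi}$ if $s=0$, and it vanishes if $s<0$. The next proposition says that the flow forgets everything about a seed except its symbol. Put
\[
[f]_q=\sup_m\,(1+|m|)^{-1}\|f(m)\|_q .
\]

\begin{proposition}\label{prop:fixed}
For each $O\in\V_\beta$ of weight $s$ there is a function $Z_O(m,\varphi)$ of spin $s$, linear in $O$, such that $U_tZ_O=Z_O$ for all $t$. For every $q<\infty$:
\begin{enumerate}
\item $\|Z_O(m)-\widehat O\|_q\le C|m|^\nu$ for all sufficiently small $\nu>0$;
\item every seed $f$ of type $(\beta,s)$ with symbol $O$ satisfies $[U_tf-Z_O]_q\to0$ as $t\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f,g,p,\eta,K$ be as in Definition~\ref{def:seed}. We may assume $p\le2$.

\emph{Choice of constants.} Choose $p_0\in(1,p)$, with conjugate exponent $p_0'$, and put $p_1=\max(4,p_0')$. Choose $\tau$ such that $e^{-\tau\Nb}$ is a contraction from $L^{p/p_0}$ to $L^4$. For a random variable $Y\ge0$,
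\[
\E_\varphi[|g(\varphi_\tau)|Y]\le(e^{-\tau\Nb}|g|^{p_0})^{1/p_0}\,(\E_\varphi Y^{p_0'})^{1/p_0'}.
\]
Estimating both factors in $L^4$ gives, for every $g\in L^p$,
\begin{equation}\label{eq:smooth}
\big\|\E_\varphi[|g(\varphi_\tau)|Y]\big\|_2\le\|g\|_p\|Y\|_{p_1}.
\end{equation}

Since $\beta$ is admissible, we can take $0<\nu\le\min(\eta,1/p_1)$ so small that
\[
\lambda:=\min_i\big(\nu(\kappa_i-\alpha_i\cdot\beta)-\nu^2|\alpha_i|^2/2\big)>0 .
\]
Put $w(m)=\sum_im_i^\nu$ and $\|u\|_w=\sup_m\|u(m)\|_2/w(m)$. We have $\E w(m_t)\le e^{-\lambda t}w(m)$. So, for $u$ as in Lemma~\ref{lem:spin},
\begin{equation}\label{eq:contract}
\|U_tu\|_w\le e^{-\lambda t}\|u\|_w .
\end{equation}
For the same reason $U_t$ does not increase the analogous norm $\|u\|_{1+w}$.

\emph{One step of the flow.} We have $1-e^{-A_\tau}\le A_\tau^\nu$ and $\|A_\tau^\nu\|_{p_1}\le(\E A_\tau)^\nu\le Cw(m)$. By \eqref{eq:smooth},
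\begin{equation}\label{eq:step}
\|(U_\tau-U^0_\tau)g\|_w\le C\|g\|_p\qquad\text{for every }g\in L^p .
\end{equation}

Next let $\Lambda=\max_i\sup_{u\le\tau}|\log(m_{i,u}/m_i)|$. This variable depends only on $B$ and has all exponential moments. Moreover
\[
|m_\tau|\le e^\Lambda|m|,\qquad A_\tau\ge e^{-\Lambda}|m|\min_iN_i([0,\tau]\times\T).
\]
Given $B$, the negative moments of the chaos bound the $L^{p_1}$ norm of $e^{-A_\tau}$ by the minimum of $1$ and $Ce^{K\Lambda}|m|^{-K}$. Apply \eqref{eq:smooth} conditionally on $B$ to $f(m_\tau)-g$. This yields $\|U_\tau(f-g)(m)\|_2\le C\min(|m|^\eta,1)\le Cw(m)$. By \eqref{eq:contract},
\begin{equation}\label{eq:forget}
\|U_t(f-g)\|_w\to0\qquad(t\to\infty).
\end{equation}

\emph{The limit.} For every integer $J\geq1$ we have the telescoping identity
\[
U_{J\tau}g=U^0_{J\tau}g+\sum_{k=0}^{J-1}U_{k\tau}(U_\tau-U_\tau^0)U^0_{(J-1-k)\tau}g .
\]
The sequence $U^0_{J\tau}g$ converges to $\widehat O$ in $L^2$ and is bounded in $L^p$. By \eqref{eq:contract} and \eqref{eq:step}, the $k$th term of the sum has $\|\cdot\|_w$-norm at most $Ce^{-\lambda k\tau}$. Using also \eqref{eq:forget}, we find that $U_{J\tau}f$ converges in $\|\cdot\|_{1+w}$ to
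\[
Z_O:=\widehat O+\sum_{k\ge0}U_{k\tau}(U_\tau-1)\widehat O .
\]
This function has spin $s$, is fixed by $U_\tau$, and satisfies $\|Z_O-\widehat O\|_w<\infty$.

Since $\widehat O$ has all moments and is fixed by $U^0_t$, H\"older's inequality gives, for every $t$,
\begin{equation}\label{eq:poly}
\|U_t\widehat O(m)-\widehat O\|_q\le C_t|m|^\nu\qquad\text{if }\nu\le1/(2q).
\end{equation}
Taking $q=2$, we see that $\|U_tZ_O-Z_O\|_w<\infty$. This difference is fixed by $U_\tau$, so it vanishes by \eqref{eq:contract}. It follows that $\|U_tf-Z_O\|_{1+w}\to0$ along all real $t$. It also follows that $Z_O=\lim_tU_t\widehat O$, so $Z_O$ does not depend on the constants chosen.

\emph{Higher moments.} For $T$ large in terms of $q$, Nelson's theorem gives
\[
\|U_Tu(m)\|_q\le e^{sT}\,\E\|u(m_T)\|_2 .
\]
Taking $u=U_{t-T}f-Z_O$ proves (2). Taking $u=Z_O-\widehat O$ and using \eqref{eq:poly} proves (1).
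\end{proof}

\section{Descendant fields and local Ward identities}

\subsection{Construction of the descendant fields}
By linearity we may assume that all elements of $\V_\beta$ are homogeneous.

\begin{defi}
For distinct interior points $x_1,\dots,x_k$, states $F,G\in\Sc$ and small $\rho$, we set
\[
\cor F{\textstyle\prod_jO_j(x_j)}G=\Big\langle F,\ \K\Big(e^{-M(\Sigma\setminus\bigcup_jB(x_j,\rho))}\prod_j(Z_{O_j})_\rho(x_j)\Big)G\Big\rangle .
\]
\end{defi}

Lemmas~\ref{lem:transfer} and~\ref{lem:slab}, with H\"older's inequality, bound this expression by $C\prod_j[Z_{O_j}]_q$ for some $q$. The bound is locally uniform in the points, and it holds with arbitrary functions in place of the $Z_{O_j}$. By \eqref{eq:flow} and $U_tZ_O=Z_O$, the definition does not depend on $\rho$, and different radii may be used at different points.

\begin{lemma}\label{lem:limit}
Let $f^j$ be seeds with symbols $O_j$. As the radii $\eps_j$ tend to $0$,
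\[
\Big\langle F,\K\Big(e^{-M(\Sigma\setminus\bigcup_jB(x_j,\eps_j))}\prod_jf^j_{\eps_j}(x_j)\Big)G\Big\rangle\longrightarrow\cor F{\textstyle\prod_jO_j(x_j)}G,
\]
locally uniformly in the points.
\end{lemma}

\begin{proof}
Use \eqref{eq:flow} to pass to a fixed radius $\rho$. This replaces $f^j$ by $U_{\log(\rho/\eps_j)}f^j$. Then apply the multilinear bound above and Proposition~\ref{prop:fixed}(2).
\end{proof}

The choice $f^j=\widehat{O_j}$ gives the convergence claimed in Theorem~\ref{thm:local}(1). The function $Z_O$ is itself a seed with symbol $O$, so we may also regularise only some of the fields.

\subsection{Derivatives of the correlation functions}

\begin{proposition}\label{prop:ward}
The correlation functions are smooth, and \eqref{eq:ward} holds.
\end{proposition}

\begin{proof}
\emph{A smooth cutoff.} Choose a smooth radial function $\chi:\C\to[0,1]$ that vanishes for $|y|\le1/2$ and equals $1$ for $|y|\ge3/4$. We require $|\nabla\chi|\le C_\eta\chi^{1-\eta}$ for every $\eta\in(0,1)$; the usual construction from $e^{-1/u}$ has this property. In the reference disc, H\"older's inequality gives
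\begin{equation}\label{eq:damp}
M^m(|\nabla\chi|)\,e^{-M^m(\chi)}\le C_\eta M^m(1)^\eta\,M^m(\chi)^{1-\eta}e^{-M^m(\chi)}\le C_\eta M^m(1)^\eta .
\end{equation}
On the slab, put $\chi_j=\chi((\cdot-x_j)/\eps)$ and
\[
C_\eps=\Big\langle F,\K\Big(e^{-M(\prod_j\chi_j)}\prod_j(O_j)_{\eps/4}(x_j)\Big)G\Big\rangle .
\]

Let $x_1$ vary within distance $\eps/20$ of a point $x_0$. The disc $D=B(x_0,\eps/3)$ contains $B(x_1,\eps/4)$ and carries no interaction, so we may replace the first field by $O_1^D(x_1)$. The same can be done at the other points. Formula \eqref{eq:wick}, the bound \eqref{eq:damp} with small $\eta$, and Lemma~\ref{lem:slab} then allow us to differentiate under the expectation. In particular $C_\eps$ is of class $C^1$.

By \eqref{eq:freeder}, $\partial_{x_1}C_\eps$ is a sum of two terms. In the first, $O_1$ is replaced by $\partial O_1$. The second has an extra factor $M(\partial\chi_1)$. If $O_1=P\in\V$, then $\bar\partial_{x_1}C_\eps$ consists of a single term, with an extra factor $M(\bar\partial\chi_1)$.

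\emph{Three seeds.} Write $O=O_1$, of type $(\beta,s)$, and condition on the outside of $B(x_1,\eps)$. By scaling, the insertions at $x_1$ are given by the following functions, computed in the reference disc:
\begin{align*}
f^0&=\E_\varphi\big[O_{1/4}(0)\,e^{-M^m(\chi)}\big]&&\text{of type }(\beta,s),\\
f^+&=\E_\varphi\big[O_{1/4}(0)\,M^m(\partial\chi)\,e^{-M^m(\chi)}\big]&&\text{of type }(\beta,s+1),\\
f^{-,i}&=\E_\varphi\big[P_{1/4}(0)\,M_i(\bar\partial\chi)\,e^{-M^m(\chi)}\big]&&\text{of type }(\alpha_i,s-1).
\end{align*}
More precisely, $C_\eps$ contains $f^0_\eps(x_1)$, and the second term of $\partial_{x_1}C_\eps$ contains $f^+_\eps(x_1)$. The derivative $\bar\partial_{x_1}C_\eps$ contains $\sum_i\mu_if^{-,i}_\eps(x_1)$, because
\[
\eps^{-s-1}m_i(x_1,\eps)=\mu_i\,\eps^{|\alpha_i|^2/2-(s-1)}e^{\alpha_i\cdot c_{x_1,\eps}}.
\]

Since $\chi$ is radial, the three functions have spins $s$, $s+1$ and $s-1$. They are seeds for the following reasons.
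\begin{itemize}
\item The function $f^0$ has free part $\widehat O$, because $1-e^{-M^m(\chi)}\le M^m(1)^{1/4}$.
\item The function $f^+$ has free part $0$, by \eqref{eq:damp} with $\eta=1/4$.
\item The function $f^{-,i}$ has free part $g_i=\E_\varphi[P_{1/4}(0)M_i(\bar\partial\chi)]$. Indeed $M_i(\D)$ has a moment of some order larger than $1$, since $|\alpha_i|<2$. Hence, for $p$ close to $1$ and small $\eta$, the variable $|P_{1/4}(0)|M_i(\D)M^m(1)^\eta$ has $L^p$ norm at most $C|m|^\eta$.
\end{itemize}

\emph{The symbol of $f^{-,i}$.} By scaling, $U^0_tg_i$ is given by the formula for $g_i$ with $\chi$ replaced by $\chi^t=\chi(e^t\,\cdot)$ and $P$ placed on a correspondingly smaller circle. Let $h$ be the harmonic extension of $\varphi$. By Girsanov's theorem, inserting $M_i(d^2y)$ shifts the field by $\alpha_i$ times the Dirichlet Green function with pole at $y$. Therefore
\[
U_t^0g_i=\int_\D\bar\partial\chi^t(y)\,(1-|y|^2)^{|\alpha_i|^2/2}e^{\alpha_i\cdot h(y)}\,P\Big(\partial^kh(0)+\frac{(k-1)!}2(y^{-k}-\bar y^k)\alpha_i\Big)d^2y .
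\]
The factor multiplying $\bar\partial\chi^t$ is a convergent series in $y^j\bar y^l$, with $l\ge0$ and $j$ bounded below. Only the terms with $j=l-1$ survive the angular integration, and they are of order $e^{-2lt}$. Moreover $\int\bar\partial\chi^t(y)\,y^{-1}d^2y=\pi$. The limit as $t\to\infty$ is thus obtained by setting $\bar y=0$ and taking $\pi$ times the residue in $y$. By \eqref{eq:screening}, the symbol is $\pi Q_iP$.

\emph{Conclusion.} By Lemma~\ref{lem:limit}, $C_\eps$ and the derivatives computed above converge locally uniformly. Hence the correlations are continuous, and \eqref{eq:ward} holds in the sense of distributions. Iterating the first identity shows that all derivatives $\partial_{x_j}^l$ of a correlation are continuous. After multiplication by a test function, Plancherel's theorem places it in every Sobolev space. It is therefore smooth.
\end{proof}

\subsection{Fusion of descendant fields}

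\subsubsection{Several fields in a small disc}
Let $O_j$ have type $(\beta_j,s_j)$, and let $y_1,\dots,y_k\in\D$ be distinct. In the reference disc define, for small $\rho$,
\[
f_{\mathbf y}(m,\varphi)=\E_\varphi\Big[e^{-M^m(\D\setminus\bigcup_jB(y_j,\rho))}\prod_j(Z_{O_j})_\rho(y_j)\Big],\qquad g_{\mathbf y}(\varphi)=\E_\varphi\Big[\prod_j(O_j)_\rho(y_j)\Big].
\]

\begin{lemma}\label{lem:fusion}
Inserting $\prod_jO_j(x+\delta y_j)$ in a correlation is the same as removing the interaction from $B(x,\delta)$ and inserting
\[
\delta^{\sum_j(|\beta_j|^2/2-s_j)}\,e^{\sum_j\beta_j\cdot c_{x,\delta}}\,f_{\mathbf y}\big(m(x,\delta),\varphi_{x,\delta}\big).
\]
Moreover $\|f_{\mathbf y}(m)-g_{\mathbf y}\|_2\le C(|m|^\eta+|m|^K)$ for some $K\ge\eta>0$, locally uniformly in $\mathbf y$.
\end{lemma}

\begin{proof}
Represent the fields at radius $\delta\rho$, condition on the outside of $B(x,\delta)$, and rescale by \eqref{eq:radial}. This gives the first claim.

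Proposition~\ref{prop:fixed}(1) and Lemma~\ref{lem:transfer} give $\|(Z_{O_j}-\widehat{O_j})_\rho(y_j)\|_q\le C|m|^\nu$ for any given $q$ and small $\nu$. The exponential factor differs from $1$ by at most $M^m(1)^\nu$, which satisfies the same bound. Expand the product and apply H\"older's inequality.
\end{proof}

\subsubsection{Contour integrals around an insertion}

\begin{proposition}\label{prop:contour}
Let $P\in\V$ and $O\in\V_\beta$, with $\beta$ admissible. Inside correlations, for every $l\in\Z$,
\begin{equation}\label{eq:ope}
\lim_{\delta\to0}\frac1{2\pi\ii}\oint_{|z-x|=\delta/2}(z-x)^lP(z)O(x)\,dz=(P_{(l)}O)(x).
\end{equation}
If $P$ is a density, then on every small circle around $x$
\begin{equation}\label{eq:localcharge}
\frac1{2\pi\ii}\oint j_P\ O(x)=(P_{(0)}O)(x).
\end{equation}
\end{proposition}

\begin{proof}
Let $s$ and $s'$ be the weights of $P$ and $O$. Apply Lemma~\ref{lem:fusion} with $P$ at a point $y$ with $|y|=1/2$, and $O$ at $0$. Rotating the reference disc gives
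\[
f_y(m,\varphi(\cdot+\vartheta))=e^{\ii(s+s')\vartheta}f_{e^{\ii\vartheta}y}(m,\varphi).
\]
So $f=\frac1{2\pi\ii}\oint y^lf_y\,dy$ has spin $s+s'-l-1$, and it is a seed of type $(\beta,s+s'-l-1)$. By \eqref{eq:freeope} its symbol is $P_{(l)}O$. The integral in \eqref{eq:ope} is the insertion $f_\delta(x)$, so Lemma~\ref{lem:limit} proves \eqref{eq:ope}.

Now let $P$ be a density. Then $R_i$ has type $(\alpha_i,s-2)$. Let $f^i_y$ be the function of Lemma~\ref{lem:fusion} for the pair $R_i,O$. The term $\mu_i\oint R_i(z)O(x)\,d\bar z$ comes with the prefactor
\[
\mu_i\,\delta^{1+|\alpha_i|^2/2-(s-2)+|\beta|^2/2-s'}e^{(\alpha_i+\beta)\cdot c_{x,\delta}}=m_i(x,\delta)\ \delta^{|\beta|^2/2-(s+s'-1)}e^{\beta\cdot c_{x,\delta}} .
\]
It is therefore the insertion of type $(\beta,s+s'-1)$ defined by the function $m_i\oint f^i_y\,d\bar y$. This function has spin $(s-2)+s'+1=s+s'-1$. Because of the factor $m_i$, it is a seed with free part $0$. Its contribution thus vanishes as $\delta\to0$.

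The form $j_P$ is closed by Proposition~\ref{prop:ward}, so the left side of \eqref{eq:localcharge} does not depend on the radius. Now \eqref{eq:localcharge} follows from \eqref{eq:ope} with $l=0$.
\end{proof}

If all $Q_iP$ vanish, then $P(z)$ is holomorphic by \eqref{eq:ward}, and \eqref{eq:ope} computes its Laurent coefficients. This completes the proof of Theorem~\ref{thm:local}.

\section{Conserved charges}

From now on the potential is confining.

\subsection{Definition of the charges}
Let $P$ be a density. On a slab of length $\tau$, define $A_\tau:\Sc\to\Sc$ by
\[
\langle F,A_\tau G\rangle=\frac1{2\pi\ii}\int_{\{t\}\times\T}\cor F{j_P}G ,
\]
where the circle is oriented by increasing $\theta$. Lemma~\ref{lem:slab} shows that this is well defined. By Stokes' formula it does not depend on $t$.

Attaching an empty slab on either side gives
\[
e^{-u\Hb}A_\tau=A_{\tau+u}=A_\tau e^{-u\Hb}.
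\]
By Lemma~\ref{lem:compact} the eigenspaces of $\Hb$ lie in $\Sc$, so $A_\tau$ preserves each of them.

\begin{defi}
The charge of $P$ is the operator $\Ib_P=A_\tau e^{\tau\Hb}$ on $\Dc$. It does not depend on $\tau$.
\end{defi}

The charge commutes with $\Hb$, and it commutes with rotations because the contour is invariant under them. This is Theorem~\ref{thm:charges}(1).

If $P=\partial S$, then $R_i=Q_iS$, since $Q_i$ commutes with $\partial$. By \eqref{eq:ward}, $j_P$ is then the differential of the field $S$, so $\Ib_P=0$. Hence $\Ib_P$ depends only on the class of $P$ in $\I$.

The reflection $z\mapsto z'=a+b-\bar z$ preserves the free measure and exchanges the ends of the slab. It turns $\partial^k\Phi$ into $(-1)^k\overline{\partial^k\Phi}$. For real $O$ of weight $s$ we therefore have
\[
\cor F{O(x)}G=(-1)^s\,\overline{\cor G{O(x')}F},
\]
first for the regularised fields and then in the limit. If $P$ is real of weight $s$, the $R_i$ are real of weight $s-2$. On the contour, $j_P=\ii\,(P-\pi\sum_i\mu_iR_i)\,d\theta$. Hence $\ii^sA_\tau$ is symmetric on $\Sc$. It follows that $\ii^s\Ib_P$ is an orthogonal direct sum of finite Hermitian matrices, which proves Theorem~\ref{thm:charges}(2).

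\subsection{Commutation relations}

\begin{proposition}\label{prop:comm}
For $F,G\in\Dc$ and $O\in\V_\beta$ with $\beta$ admissible,
\begin{equation}\label{eq:comm}
\cor{\Ib_P^*F}{O(x)}G-\cor F{O(x)}{\Ib_PG}=\cor F{(P_{(0)}O)(x)}G .
\end{equation}
Moreover $[\Ib_P,\Ib_{P'}]=\Ib_{P_{(0)}P'}$.
\end{proposition}

\begin{proof}
Take $a<t_1<\operatorname{Re}x<t_2<b$. Cutting the slab between $x$ and the contour shows that the two terms on the left of \eqref{eq:comm} are the integrals of $\frac1{2\pi\ii}\cor F{j_P\,O(x)}G$ over $\{t_2\}\times\T$ and $\{t_1\}\times\T$. By Stokes' formula their difference is the integral over a small circle around $x$. So \eqref{eq:comm} follows from \eqref{eq:localcharge}.

Regard $\V\oplus\V_{\alpha_i}$ as a vertex algebra in which the products of two elements of $\V_{\alpha_i}$ vanish. Then $Q_i$ is the zero mode of $e^{\alpha_i\cdot\Phi}$, so it is a derivation. Since $(\partial R_i)_{(0)}=0$,
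\[
Q_i(P_{(0)}P')=(\partial R_i)_{(0)}P'+P_{(0)}\partial R_i'=\partial(P_{(0)}R_i').
\]
Thus applying $P_{(0)}$ to the components of $j_{P'}$ produces $j_{P_{(0)}P'}$. Apply \eqref{eq:comm} to these components, and integrate $x$ around the cylinder.
\end{proof}

This proves Theorem~\ref{thm:charges}(3).

\subsection{Independence of the charges}
Let $P_1,\dots,P_k$ commute and be linearly independent in $\I$. The $\alpha_i$ span $\R^r$, so \eqref{eq:screening} shows that there is no nonzero density of weight $1$. Let $D_j=(P_j)_{(0)}$. These are commuting derivations of the vertex algebra $\V$.

\begin{lemma}\label{lem:indep}
The operators $D_1,\dots,D_k$ on $\V$ are algebraically independent.
\end{lemma}

\begin{proof}
They are linearly independent. Indeed, $P_{(0)}\Phi_a^{(1)}$ is a nonzero multiple of $\partial$ applied to the variational derivative of $P$ with respect to $\Phi^{(1)}_a$. If it vanishes for all $a$ and $P$ has weight at least $2$, then the variational derivatives vanish, so $P\in\partial\V$.

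Next, the map $O\otimes O'\mapsto\sum_lz^{-l-1}O_{(l)}O'$ is injective on $\V\otimes\V$. To see this, take an element of the kernel. All its free correlations with fields $\partial\Phi_a(y)$ vanish. Taking residues at $y=z$ and at $y=0$ applies annihilation operators to the two factors separately. These operators send any nonzero tensor to a nonzero multiple of $1\otimes1$, whose correlation is not zero.

We finish with the standard argument on primitive elements. Let $\Psi\ne0$ be a polynomial of minimal degree $d$ such that $\Psi(D)=0$. Since $D_j1=0$, we have $\Psi(0)=0$. The derivation property and the injectivity above give $\Psi(D\otimes1+1\otimes D)=0$. So the polynomial
\[
\Psi(X+X')-\Psi(X)-\Psi(X')
\]
annihilates $\V\otimes\V$. It has degree less than $d$ in each of $X$ and $X'$, so it is zero by minimality. Hence $\Psi$ is linear, which contradicts linear independence.
\end{proof}

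\begin{proof}[Proof of Theorem~\ref{thm:charges}(4)]
Suppose that $\Psi(\Ib_{P_1},\dots,\Ib_{P_k})=0$. The charges commute and preserve finite-dimensional spaces, so they have a joint eigenvector $G\in\Dc$, with eigenvalues $\xi=(\xi_j)$. Let $O\in\V$ and $O'=\Psi(\xi+D)O$. Iterating \eqref{eq:comm} gives $\cor F{O'(x)}G=0$ for all $F\in\Dc$ and all slabs.

Since $\Dc$ is dense, the operator of any slab containing only $O'(x)$ annihilates $G$. By cutting the slab, the correlation still vanishes when further fields are inserted at times later than $\operatorname{Re}x$.

Suppose that $O'\neq0$, and let $O'_s$ be its component of highest weight $s$. Take distinct $y_1,\dots,y_l\in\D$ with positive real parts. Lemmas~\ref{lem:fusion} and~\ref{lem:limit}, applied with type $(0,0)$, give
\[
0=\lim_{\delta\to0}\delta^{l+s}\,\cor G{O'(x)\textstyle\prod_j\partial\Phi_{a_j}(x+\delta y_j)}G=\langle G,e^{-(b-a)\Hb}G\rangle\ \E g_{\mathbf y}.
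\]
Here $\E g_{\mathbf y}$ is the free correlation of $O'_s(0)$ with the $\partial\Phi_{a_j}(y_j)$, for the covariance $-\log|y-y'|$. It is a rational function of the $y_j$, so it vanishes identically. This holds for all $l$ and all $a_j$, which forces $O_s'=0$, a contradiction.

Hence $\Psi(\xi+D)=0$ on $\V$, and $\Psi=0$ by Lemma~\ref{lem:indep}.
\end{proof}

\subsection{Affine Toda theories}
Let $\I_s(\gamma)$ be the part of $\I$ of weight $s+1$ for the exponents $\alpha_i=\gamma e_i$. We use the following algebraic result. It is needed only here; Theorems~\ref{thm:local} and~\ref{thm:charges} do not depend on it.

\begin{theorem}[Feigin--Frenkel \cite{FF}]\label{thm:FF}
For an affine Lie algebra and generic $\gamma$, that is, for $\gamma$ outside a countable set, the Lie algebra $\I$ is abelian, and $\dim\I_s(\gamma)$ is the multiplicity of $s$ as an exponent.
\end{theorem}

The coupling constant of \cite{FF} is a fixed multiple of $\ii\gamma$, which does not affect genericity.

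\begin{proof}[Proof of Theorem~\ref{thm:toda}]
The $e_i$ span $\R^r$ and satisfy a linear relation with positive coefficients, so the potential is confining.

Choose real generic couplings $\gamma_l\to\gamma$. By \eqref{eq:screening}, each $\I_s(\gamma_l)$ is the complexification of a real subspace of the finite-dimensional part of weight $s+1$ of $\V/\partial\V$. Grassmannians are compact, so along a diagonal subsequence these real subspaces converge for every $s$.

The limits consist of densities for the coupling $\gamma$. Indeed, identify $\V_{\gamma e_i}$ with $\V$. Then $Q_i$ and $\partial$ depend continuously on $\gamma$, and $\partial$ is injective, so its image in each weight varies continuously. The limits also commute, since the bracket does not depend on $\gamma$.

Choose a real basis $\{P\}$ of each limit space. By Theorem~\ref{thm:charges}, the operators $\ii^{s+1}\Ib_P$ are essentially self-adjoint and algebraically independent. On each eigenspace of $\Hb$ they are Hermitian matrices which commute with each other and with the rotations. Diagonalising them simultaneously on each eigenspace gives the required basis.
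\end{proof}

\end{document}
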